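# About the domino problem in the hyperbolic plane, the case of a single convex tile

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that it is undecidable whether a single convex polygon tiles the hyperbolic plane. This remains true if all the angles are $2\pi/3$, and it also remains true if the number of sides is a suitable constant. The construction gives convex polygons which tile the hyperbolic plane, but only with a trivial symmetry group.

## 1 Introduction

Berger [3] proved that no algorithm decides whether a finite set of tiles can tile the Euclidean plane. Robinson asked the same question for the hyperbolic plane, and settled the case where one tile is placed in advance [18]. The general case was shown undecidable by Margenstern [14, 15] and, independently, by Kari [12]. The result was later extended to surface groups [1], and then to all hyperbolic groups which are not virtually free [2]. In all these proofs, the number of tiles grows with the simulated machine.

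How few tiles suffice has mainly been studied in Euclidean spaces. In the plane, Ollinger [17] used five tiles, Demaine and Langerman [4] three, and Stade [19] two, or one with additional matching rules. In dimension three, one polycube is enough [5]. Džuklevski [6] proved undecidability for sets of convex tiles in the Euclidean plane, leaving open the case of a fixed number of them. In the hyperbolic plane, there are sets of tiles whose tilings have no symmetry of infinite order [8], and single convex tiles with no cocompact tiling [16, 13]. Maiti [13] also constructed convex tiles with arbitrarily large finite Heesch numbers. To our knowledge, the decision problem for one tile, see [7], has remained open there, even without convexity.

We solve it here. A polygon is given by its vertices, which have real algebraic coordinates in the Poincaré disc. It **tiles** if congruent copies of it cover the plane with disjoint interiors. Reflections are allowed, there are no matching rules, and tilings are not assumed to be edge-to-edge.

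**Theorem 1** *Let $q\ge3$ be odd. From a Turing machine, one can compute a convex polygon $P$, all of whose angles are $2\pi/q$, which tiles the hyperbolic plane if and only if the machine does not halt on the blank tape. Every tiling by $P$ has a trivial symmetry group.*

This covers every angle for which the problem can be hard. An equiangular convex polygon can tile only if its angle is $2\pi/q$ for some integer $q$, and for even $q$ it always tiles by reflections. In Theorem 1, the number of sides depends on the machine. If the angles may differ, it can be fixed.

**Theorem 2** *There is an integer $n$ such that no algorithm decides whether a given convex $n$-gon, whose angles are rational multiples of $\pi$, tiles the hyperbolic plane.*

The proofs use several earlier ideas. As in [14], the plane is organized into rows, and nested brackets play a central part. As in [12], we simulate a machine started from an arbitrary configuration, and Lemma 1 is a version for stacks of Hooper's recursion [10]. As in [17, 4, 19], many possible states are written along one tile, whose position selects one of them. Lemma 5 adapts the covers of Hodkinson and Otto [9]. The main difficulty is that the unused states also touch other tiles. We make the next row absorb them while it still carries its own information.

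Section 2 introduces the combinatorial tools. Section 3 implements them in one Wang tile, then in one polygon, and proves the theorems.

## 2 New ingredients

### 2.1 Stack programs

A **stack program** has finitely many stacks, a finite alphabet and a finite directed graph. The arcs of the graph are the **instructions**. Each carries an operation $\mathrm{push}_i(x)$ or $\mathrm{pop}_i(x)$ on a stack $i$, the latter being possible only when $x$ is on top. A **run** is an infinite path which can be executed from some initial, infinite, contents of the stacks. Equivalently, when the pushes and pops of each stack are matched like brackets, matched operations have the same symbol.

A **machine** $\mathcal M$ is a stack program with an initial vertex, from which it never pops a symbol that it has not pushed. It is **live** if it has an infinite execution from this vertex. A Turing machine started on the blank tape is simulated by such a machine, which is live exactly when the Turing machine does not halt.

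**Lemma 1** *From a machine $\mathcal M$, one can compute a stack program $\Pi$ which has a run if and only if $\mathcal M$ is live. No run of $\Pi$ is periodic.*

*Proof.* We add a control stack $C$ and two stacks $D_0,D_1$, whose symbols are a **token** and a **wall**. The program consists of two procedures $Z_e$, $e\in\{0,1\}$.

1. Push a wall on $D_{1-e}$. Let $s$ be the initial vertex of $\mathcal M$.
2. While the top of $D_e$ is a token: pop it; call $Z_{1-e}$; push a token on $D_{1-e}$; execute an instruction of $\mathcal M$ leaving $s$, update $s$, and push the name of the instruction on $C$.
3. While the top of $D_{1-e}$ is a token: pop it; call $Z_{1-e}$; push a token on $D_e$; pop the name of an instruction from $C$ and execute the inverse operation.
4. Pop the wall from $D_{1-e}$ and return.

**Algorithm 1** *The procedure $Z_e$.*

A call pushes on $C$ a return address, which includes $s$. A return from $Z_e$ pops the address of one of the two calls in $Z_{1-e}$. A test is a pop followed by a push.

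The **size** of a call of $Z_e$ is the number of tokens then on top of $D_e$. Consider a call of finite size $j$ which is not blocked. By induction on $j$, it makes calls of sizes $0,\dots,j-1,j-1,\dots,0$, performs $j$ steps of $\mathcal M$ from the initial vertex, undoes them, and returns with all stacks as it found them. A call of infinite size makes calls of all finite sizes. So, if $\mathcal M$ is live, we get a run by starting $Z_0$ with infinitely many tokens.

Conversely, we claim that every run contains calls of arbitrarily large finite size. Otherwise, all calls made during the run have size at most some $k$, and they all return. Disregard them. What remains is the end of the procedure in which the run starts, then the end of the procedure to which it returns, and so on. Each of these terminates, because the sizes of its calls increase strictly during line 2 and decrease strictly during line 3. Hence there are infinitely many such returns.

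If the $j$-th one is from $Z_e$, let $t_j$ be the number of tokens then on top of $D_e$. The resumed procedure $Z_{1-e}$ adds a token to $D_e$ or to $D_{1-e}$. In both cases, its line 3 later moves all the top tokens of $D_e$ to $D_{1-e}$. Thus $t_{j+1}\ge t_j+1$, and a call of size $t_j-1$ is made when $t_j\geq1$. This contradicts the bound $k$.

By the claim and König's lemma, $\mathcal M$ is live if there is a run. Finally, in a periodic run the time between a push and its matching pop is bounded, whereas the address of a call of size $j$ stays on $C$ for at least $j$ steps. $\square$

### 2.2 The labels and the rows

Fix a stack program and an odd $q\ge3$. We work in the tessellation $\{n,q\}$, $n\ge7$, where $q$ regular $n$-gons meet at each vertex. Each side of each tile gets a label, so that each edge bears two labels.

A **thread** is a triple $(i,x,b)$, where $i$ is a stack, $x$ a symbol, and $b$ an opening or a closing bracket. The letter $\theta$ denotes a thread or $\emptyset$. A **signal** is a triple $h=(\tau,p,w)$, where $\tau$ is an instruction, $p\in\{0,1,2,3\}$ is the **phase**, and $w\in\{0,1,2\}$. The **labels** are
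$$N,\ M_1,\ M_2,\ M_3,\ L,\ R,\ A_h,\ B_{h,\theta},$$
together with the **tops** $T_0,T_1,T_2,K_1,K_2,K_3,U_{\tau,\theta}$. The relation $x\rhd y$, read "$y$ may lie under $x$", holds in the following cases:

- $M_j\rhd K_j$;
- $B_{(\tau,p,w),\theta}\rhd U_{\tau,\theta}$;
- $T_j\rhd T_{j+1}$, indices modulo $3$;
- $x\rhd T_0$, if $x$ is neither an $M_j$ nor a $T_j$.

We never have both $x\rhd y$ and $y\rhd x$. Indeed, both labels would be tops, hence both would be $T$'s, and the third case excludes this.

A **block** is a word
$$A_h\ L\ Y\ R\ B_{h',\theta}$$
which obeys the rules below, where $Y$ is empty or is a single top. The only exception is that, for $q=3$, we take $Y=U_{\tau_0,\theta_0}T_0$ in place of $Y=U_{\tau_0,\theta_0}$. We speak of $U$-blocks and $K_j$-blocks. Picture a tile with $Y$ above, $L$ on the left, $R$ on the right, and all other sides below, $A_h$ being the leftmost and $B_{h',\theta}$ the rightmost.

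(R1) The signals $h=(\tau,p,w)$ and $h'=(\tau,p',w')$ have the same instruction. In a block containing $U_{\tau_0,\theta_0}$, the arc $\tau$ starts where $\tau_0$ ends.

(R2) We have $(p,p')=(3,0)$ in a $U$-block, $(p,p')=(j-1,j)$ in a $K_j$-block, and $p'=p$ otherwise.

(R3) A $U$-block **receives** $\theta_0$, and other blocks receive $\emptyset$. The block **emits** $\theta$. It emits what it receives and has $w'=w$, with two exceptions:

- If $\tau$ is $\mathrm{push}_i(x)$, a $K_1$-block creates and emits an opening thread of stack $i$ with symbol $x$, and a $K_3$-block does the same with a closing one.
- If $\tau$ is $\mathrm{pop}_i(x)$ and the block receives a thread of stack $i$, it follows a line of Table 1.

| bracket | $w$ | $w'$ | the thread is |
|---|---|---|---|
| opening | 0 or 1 | 1 | emitted |
| opening | 0 or 1 | 2 | erased, and its symbol must be $x$ |
| closing | 0 | 0 | emitted |
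| closing | 2 | 0 | erased |

**Table 1** *The treatment of the threads of stack $i$ by $\mathrm{pop}_i(x)$.*

The **kind** of a corner of a tile is the pair of labels of its two sides, in clockwise order around the tile. We list the corners at a vertex counterclockwise, so that the second side of each touches the first side of the next. A **chain** from $y$ to $y'$ is a sequence
$$(y,R),(L,R),\dots,(L,R),(L,y'),$$
or the single corner $(y,y')$. A vertex is **legal** if its corners have one of two forms.

(V) A corner $(x',x)$, then a chain of $q-1$ corners from $y$ to $y'$, where $x\rhd y$, $x'\rhd y'$, and $y$ is not a $U$.

(Λ) The corners $(A_h,L)$ and $(R,B_{h,\theta})$, then a chain of $q-2$ corners from $U_{\tau,\theta}$ to $T_0$, where $\tau$ is the instruction of $h$.

Let $W$ be a cyclic word of length $n$ made of blocks, of letters $N$, and of exactly one factor $M_3M_2M_1$. A **legal labelling** writes $W$ clockwise on every tile, so that all vertices are legal.

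In a legal labelling, the labels of an edge are either $L$ and $R$, or $x$ and $y$ with $x\rhd y$. In the second case, the side labelled $x$ is **passive**. All other sides are **active**. This does not depend on the end from which we look at the edge.

Both sides of a corner in a chain are active, and both sides of the first corner of (V) are passive. So a tile changes between passive and active sides only at the first two corners of (Λ). Its active sides therefore form the factors $LYR$ of some of its blocks, which we call **active blocks**. By (Λ), the side $R$ of an active block touches the side $L$ of another one, its **right neighbour**, and the signal $h'$ of the first is the signal $h$ of the second. Also, an active $U$ lies under the side $B$ of an active block, and conversely such a side $B$ always has a $U$ under it.

**Lemma 2** *In a legal labelling, every tile has exactly one active block.*

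*Proof.* Follow the passive sides of a tile $X$ counterclockwise. The chains at their vertices fit together into a sequence of active blocks of other tiles, each being the right neighbour of the previous one. The sides $M_j$ are always passive, and the $K_j$-blocks of the sequence are exactly those under $M_j$.

If $X$ has no active block, the sequence is cyclic. It contains a $K_1$-block and no $U$-block. By (R2), the phase increases somewhere and never decreases, which is impossible.

Otherwise, consider a maximal interval of passive sides. It goes from the side $A$ of an active block to the side $B$ of an active block. Its sequence starts and ends with a $U$-block, and contains no other one. Between these two, the phase goes from $0$ to $3$, so the interval contains $M_1$. As $M_1$ occurs once in $W$, there is only one such interval. $\square$

From now on, we identify a tile with its active block. The **children** of $X$ are the tiles of the above sequence, except the first. The last child, denoted by $\nu(X)$, is the $U$-block under the side $B$ of $X$. Every tile is a child of exactly one tile: this is read from its first top or, if $Y$ is empty, from the vertex at its corner $(L,R)$.

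A **row** is an orbit of the right neighbour map. We read it as a bi-infinite sequence, which is periodic if the orbit is finite. The definitions and (R1) give the following.

**Lemma 3** *The children of the tiles of a row form a row, called the next row. All tiles of a row have the same instruction, and the instructions of successive rows form a path. The tile $\nu(X)$ receives what $X$ emits. The children of each tile contain exactly one **marker group**: a $K_1$-block, $q-3$ blocks with $Y$ empty, a $K_2$-block, $q-3$ blocks with $Y$ empty, and a $K_3$-block, consecutively.*

### 2.3 The brackets

Number successive rows $0,1,2,\dots$, with instructions $\tau_0,\tau_1,\tau_2,\dots$

**Lemma 4** *(i) In a legal labelling, $\tau_1\tau_2\cdots$ is a run.*

*(ii) Conversely, assume that $\tau_1\tau_2\cdots$ is a run, that row $0$ emits no thread, and that the rows $1,\dots,t-1$ obey the rules. Then the values $w$ in row $t$ can be chosen so that (R3) holds.*

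*Proof.* A thread emitted by $X$ passes through $\nu(X),\nu^2(X),\dots$ until it is erased, and threads keep their left-to-right order. Call a thread **new** if it is created in a row $t\ge1$. The two threads created in a marker group form a **pair**. We use two facts.

(a) A pair encloses only threads created by later pushes, since there is no $U$-block in a marker group. In particular, pairs never cross.

(b) A pair encloses a pair created by each later push made while it exists. Indeed, between $\nu(X)$ and $\nu(X')$, for distinct $X,X'$ in a row, there is a whole marker group.

Fix a stack $i$. Let $S_t$ be the list of the pushes on this stack among $\tau_1,\dots,\tau_t$ which are still unmatched at time $t$. We show by induction that the new threads of stack $i$ emitted by row $t$ are exactly those created by the members of $S_t$. The only case to check is $\tau_t=\mathrm{pop}_i(x)$ with $S_{t-1}$ non-empty. We ignore the threads of the other stacks, as they do not change $w$.

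By (a), a pair created by the last member of $S_{t-1}$ encloses no thread. Between its two brackets, $w$ can be neither $0$ nor $1$, by Table 1. So $w=2$, both threads are erased, and their symbol is $x$.

By (a) and (b), a pair created by another member encloses a non-empty set of complete pairs. Its opening bracket is thus followed by an opening one, which forbids $w'=2$. Its closing bracket is preceded by a closing one, which gives $w=0$. So both threads are emitted. This completes the induction, and shows that matched operations have the same symbol, which is (i).

For (ii), take $w=0$ unless $\tau_t$ is a pop on a stack $i$ for which there are threads. In that case, take $w=2$ inside the pairs of the last member of $S_{t-1}$. Elsewhere, take $w=1$ or $w=0$ according to whether the nearest thread of stack $i$ on the left is opening or closing. The description just given shows that Table 1 is obeyed. $\square$

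### 2.4 The colours

A polygon cannot display labels. It can only ask that two touching sides have equal lengths. The next lemma turns any rule on vertices into equalities of colours on edges.

**Lemma 5** *Let $d\ge3$ be odd, let $\mathcal K$ be a finite set of at least two kinds, and let $\mathcal A\subset\mathcal K^{\mathbb Z/d}$ be a set of **admitted** sequences. One can compute a finite directed graph, whose vertices are called **colours**, with the following properties. Each colour $c$ has a **grade** $g(c)\in\mathbb Z/d$. Each arc $c\to c'$ satisfies $g(c')=g(c)+1$ and has a kind in $\mathcal K$, determined by $c$ and $c'$. Moreover:*

*(i) A closed walk of length $d$, using arcs in either direction, is a directed cycle or its reverse. The kinds of this cycle, indexed by the grades of the origins of its arcs, form an admitted sequence.*

*(ii) If $(k_j)$ is admitted, every arc of kind $k_j$ starting at grade $j$ lies on a cycle with the kinds $(k_j)$.*

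*(iii) If $m>d$ and $m\equiv g(c')-g(c) \pmod d$, every sequence of $m$ kinds is realized by a path from $c$ to $c'$.*

*Proof.* Identify $\mathcal K$ with a cyclic group. A **point** is a triple $(g,\alpha,\beta)\in\mathbb Z/d\times\mathcal K\times\mathcal K$. There is a **step** of kind $\beta+\alpha'$ from $(g,\alpha,\beta)$ to $(g+1,\alpha',\beta')$.

Given end points $a_0,a_m$ with suitable grades and $m\ge2$, any $m$ kinds are realized by steps through points $a_1,\dots,a_{m-1}$. The coordinates $\beta$ of $a_1,\dots,a_{m-2}$ can even be chosen freely, and they determine the rest.

A **circuit** is a set of $d$ points, one of each grade. It is **bad** if its sequence of kinds is not admitted. A colour is a pair $(a,\chi)$, where $a$ is a point and $\chi$ assigns a bit to each bad circuit. There is an arc $(a,\chi)\to(a',\chi')$ if there is a step from $a$ to $a'$ and $\chi(u)\ne\chi'(u)$ for every bad circuit $u$ containing both points. The arc has the kind of the step.

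In (i), a sum of $d$ terms $\pm1$ is odd and divisible by $d$, so all its terms are equal. If the resulting circuit $u$ were bad, the bit $\chi(u)$ would change $d$ times around the cycle, which is impossible.

Next, a path of steps which is contained in no bad circuit lifts to a path of arcs, with any prescribed colours over its two ends. Indeed, for each bad $u$, some step puts no condition on the bit of $u$, and we propagate this bit from both ends towards that step.

For (ii), join the end of the given arc to its origin by $d-1$ steps of the required kinds. Their points form a circuit which is not bad, so the path lifts. For (iii), choose the steps with $a_d\ne a_0$, using the free coordinate of $a_{d-1}$. No circuit contains both points, so the path lifts. $\square$

By (iii), arcs of all kinds leave every colour. Hence, by (ii), every admitted sequence is realized by a cycle through any given colour. Finally, we replace each colour by five copies, numbered $1$ to $5$, the arcs ignoring these numbers. This preserves the lemma.

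## 3 The proof of the main theorems

### 3.1 Implementation in a single Wang tile

Apply Lemma 5 with $d=q$. The kinds are the pairs of labels, and the admitted sequences are the legal vertices, with all their cyclic shifts. A word of labels is **coloured** if each letter has a colour, and consecutive letters $x,y$ have colours joined by an arc of kind $(x,y)$.

By Lemma 5(iii), there is a coloured cyclic word $N^{2d}$. Let $F_j$ be this word, written with the $j$-th copies of its colours. We form a coloured cyclic word $W$ from the following pieces:

- all the coloured blocks;
- one coloured word $M_3M_2M_1$;
- the word $F_1^rF_2^rF_3^rF_4^rF_5^r$, where $r$ will be chosen in section 3.2.

Consecutive pieces are joined by letters $N$, using Lemma 5(iii). Let $n$ be the length of $W$. It is a multiple of $d$, because of the grades. Our **Wang tile** is the tile of $\{n,q\}$ whose sides bear the colours of $W$. It may be rotated and reflected, and touching sides must have the same colour. The **handedness** of a copy is the direction in which it bears $W$.

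**Lemma 6** *The Wang tile tiles $\{n,q\}$ if and only if the stack program has a run. In every tiling, all tiles have the same handedness and, after a possible global reflection, the labelling is legal.*

*Proof.* In a tiling, the colours at a vertex form a closed walk of length $q$. By Lemma 5(i), the tiles at this vertex have the same handedness. So all tiles do, and we may assume that they bear $W$ clockwise. The same lemma shows that every vertex is legal, and Lemma 4(i) gives a run.

Conversely, let $\tau_0\tau_1\cdots$ be a run. Fix a central tile. The tiles touching it form ring $0$, the further tiles touching ring $0$ form ring $1$, and so on. We use the standard description of these rings. Each is a cycle of tiles in which consecutive tiles share an edge. Each vertex of its outer boundary belongs to one or two of its tiles. A tile of the next ring meets it in a vertex or an edge if $q>3$, and in one or two edges if $q=3$. We think of the centre as being above.

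Give the central tile a coloured cyclic word $N^n$. We make ring $t$ into a row with instruction $\tau_t$. At each outer vertex shared by two of its tiles, we also reserve a cycle of colours of type (Λ) containing their two corners. The construction of ring $t$ has four steps.

1. Choose its tops. Put the appropriate $U$ under the side $B$ of each active block of the previous ring, $K_j$ under each $M_j$, and the $T_j$ with $x\rhd T_j$ under any other side $x$. They take the colours of the sides above them.
2. At each inner vertex of the ring which belongs to only one earlier tile, extend the corner of that tile to a cycle of type (V), by Lemma 5(ii). The other inner vertices already have a reserved cycle. All sides $L$ and $R$ of the ring are now coloured.
3. Choose the signals and the threads. Ring $0$ has no $U$-block or $K_j$-block, and we give it the constant signal $(\tau_0,0,0)$. In a later ring, there is one marker group between consecutive $U$-blocks, so (R2) can be satisfied, and Lemma 4(ii) gives the values $w$.
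4. At the outer end of each edge between two tiles of the ring, reserve a cycle of type (Λ), with the required signal and thread, through the colour of this edge. This colours the sides $A$ and $B$.

Each tile of the ring now bears a coloured block. This block occurs in $W$, so we can write $W$ on the tile accordingly. The remaining sides face the next ring and are not yet subject to any constraint.

We obtain a valid tiling outside the central tile. It contains arbitrarily large balls, so König's lemma gives a tiling of the whole of $\{n,q\}$. $\square$

### 3.2 Implementation in a convex polygon

Let $c_1,\dots,c_n$ be the colours of $W$. For each colour $c$, set
$$v_c=\sum_{j\,:\,c_j=c}\Big(1,\ \cos\frac{2\pi j}{n},\ \sin\frac{2\pi j}{n}\Big).$$
Let $f_j$ be the first colour of $F_j$. As $r\to\infty$, the five words $F_j^r$ occupy, in the limit, five consecutive fifths of $W$. Hence $v_{f_j}/n$ tends to $\kappa\,(1,\lambda\cos\varphi_j,\lambda\sin\varphi_j)$, with $\kappa,\lambda\neq0$ and five distinct angles $\varphi_j$. Three points of a circle are never collinear. So we can find, by search, a value of $r$ such that:

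$(*)$ any three of the vectors $v_{f_1},\dots,v_{f_5}$ are linearly independent.

**Lemma 7** *Assume $(*)$, and let $q\ge3$. For all angles $\alpha_1,\dots,\alpha_n$ sufficiently close to $2\pi/q$, there is a convex $n$-gon with these angles, in which the sides $j$ and $k$ have the same length if and only if $c_j=c_k$.*

*Proof.* Give a length $\ell_c$ to each colour $c$ occurring in $W$. From a fixed unit tangent vector, advance by $\ell_{c_1}$, turn by $\pi-\alpha_1$, advance by $\ell_{c_2}$, and so on. Let $\Phi(\ell,\alpha)\in\mathrm{PSL}_2(\mathbb R)$ map the initial vector to the final one. The regular $n$-gon with angles $2\pi/q$ is a solution of $\Phi=1$, and all nearby solutions are convex polygons.

At the regular polygon, the derivative of $\Phi$ with respect to the length of side $j$ is the infinitesimal translation along this side. Take as a basis of the Lie algebra the rotation about the centre and two suitable orthogonal translations through it. The derivative then has coordinates
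$$\Big(\sinh\rho,\ \cosh\rho\,\cos\frac{2\pi j}{n},\ \cosh\rho\,\sin\frac{2\pi j}{n}\Big),$$
where $\rho>0$ is the inradius. So, up to a fixed invertible matrix, $\partial\Phi/\partial\ell_c=v_c$.

By $(*)$, the derivative with respect to $\ell$ is onto. For any $c\ne c'$, its kernel contains a vector with coordinates $1$ at $c$ and $0$ at $c'$: solve for three of the $f_j$ different from $c$ and $c'$. Thus the kernel lies in none of the hyperplanes $\ell_c=\ell_{c'}$, and it contains a vector whose coordinates are pairwise distinct.

By the implicit function theorem, this vector is tangent to a curve of equiangular solutions. Choose a point of the curve near the regular polygon, where the lengths $\ell_c$ are pairwise distinct and the derivative is still onto. A second application of the theorem, at this point, allows the angles to vary. $\square$

When the angles are given rational multiples of $\pi$, the requirements of Lemma 7 are polynomial conditions on the vertices, with algebraic coefficients. By Tarski's theorem [20], we can decide whether they have a solution and, if so, compute an algebraic one.

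### 3.3 The proof of Theorem 1

Take the program of Lemma 1, its word $W$, and the polygon $P$ of Lemma 7 with all angles $2\pi/q$.

In a tiling by $P$, consider a vertex of a tile. It is a vertex of $j\ge1$ tiles, and it lies inside a side of $b\in\{0,1\}$ tiles, with $2\pi j/q+b\pi=2\pi$. As $q$ is odd, $b=0$ and $j=q$. So the tiling is edge-to-edge and is combinatorially $\{n,q\}$. Touching sides have the same length, hence the same colour, and we get a tiling by the Wang tile.

Conversely, glue copies of $P$ as prescribed by a tiling with the Wang tile. The result is a complete, simply connected surface of curvature $-1$, that is, the hyperbolic plane. Lemmas 6 and 1 now give the equivalence stated in the theorem.

It remains to study the symmetries. A symmetry of $P$ preserves the colours, hence the direction of the arcs and their kinds. It fixes the unique corner $(M_2,M_1)$, so it is trivial. Therefore a symmetry $\gamma$ of a tiling preserves the labels. It also preserves the orientation, since all tiles have the same handedness. So it commutes with $\nu$ and with the right neighbour map.

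Adjacent tiles lie in the same row or in successive rows, so the rows form a single sequence $(\rho_t)_{t\in\mathbb Z}$. There is a $k$ with $\gamma(\rho_t)=\rho_{t+k}$ for all $t$. If $k\ne0$, the run of Lemma 4 is periodic, contrary to Lemma 1. Thus $\gamma$ shifts each row along itself, moving the tiles of $\rho_t$ by a distance of $\Delta_t$ tiles.

As each tile has at least two children, $\Delta_{t+1}\ge2\Delta_t$. Letting $t\to-\infty$, we find a $t$ with $\Delta_t=0$. Then $\gamma$ fixes a tile, so it is the identity. This proves Theorem 1. $\square$

### 3.4 The proof of Theorem 2

We now use one fixed word $W$, and let the odd integer $q\ge7$ be the input. The labels and the blocks of section 2.2 are already the same for all these $q$. We need a program which reads $q$, and a set of colours which does not depend on $q$.

*Reading the integer $q$*

Add a stack $0$ with symbols $\#$ and $1$. It may be popped, it has no ordinary push, and it has two new operations. The operation $\mathrm{load}$ pushes $\#$ and then $q-3$ symbols $1$. The operation $\mathrm{clear}$ removes everything down to the topmost $\#$, included. We extend (R3), without reference to $q$:

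- A $\mathrm{load}$ acts as $\mathrm{push}_0(\#)$. In addition, a block with $Y$ empty creates a thread of stack $0$ with symbol $1$ if its phase is $1$ or $2$. The thread is opening in phase $1$ and closing in phase $2$.
- A $\mathrm{clear}$ treats the threads of stack $0$ with symbol $\#$ as $\mathrm{pop}_0(\#)$ does. Those with symbol $1$ leave $w$ unchanged, and are erased exactly when $w=2$.

Lemma 4 remains true. In a $\mathrm{load}$, each marker group creates $q-2$ nested pairs. We count them as successive pushes, from the outermost to the innermost, and then (a) and (b) still hold.

Consider a $\mathrm{clear}$. If the list $S_{t-1}$ is empty, it concerns no new thread and only the initial content of the stack. Otherwise, the argument for a pop, applied to the threads with symbol $\#$, shows that the new ones which are erased are those of the last $\#$ in the list. The later members of the list come from the same $\mathrm{load}$. Their threads lie inside these pairs, where $w=2$, and they are erased. Any other new thread with symbol $1$ lies outside these pairs, but inside a new pair with symbol $\#$. The nearest thread with symbol $\#$ on its left is then closing, or opening and not erased. So $w\ne2$, and the thread is emitted. For (ii), choose $w$ as before, using only the threads with symbol $\#$.

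Fix a Turing machine for which the set of odd $q\ge7$ such that it halts on input $q-3$ is undecidable. Let $\mathcal M$ execute $\mathrm{load}$, copy the symbols $1$ to a work stack until it pops $\#$, and then simulate this Turing machine.

In Algorithm 1, the operations on stack $0$ are not undone in line 3. Instead, between lines 2 and 3, we execute $\mathrm{clear}$ if the vertex $s$ shows that $\mathcal M$ has loaded and has not yet popped $\#$. A completed call still restores all stacks, so the proof of Lemma 1 is unchanged. We obtain one program $\Pi$ for which the existence of a run is undecidable as a function of $q$.

*The fixed word*

Apply Lemma 5 with $d=5$. A kind is now a pair of labels together with a **weight** in
$$\{0\}\cup\{\pm\mathbf e_g,\ \pm\mu\,\mathbf e_g\ :\ g\in\mathbb Z/5\},$$
where the $\mathbf e_g$ are basis vectors and $\mu$ is an indeterminate.

Given five kinds $(k_g)$, write the sum of their weights as $\sum n_g\mathbf e_g$. List their pairs of labels, and write $[n_g]$ just before the pair of $k_g$ whenever $n_g\ne0$. The sequence is admitted if the result is, up to a cyclic shift, one of the following, with the conditions on labels of (V) and (Λ) in the first two cases:

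(V1) $\ (x',x)\ (y,R)\ [\mu]\ (L,R)\ (L,R)\ (L,y')$;

(Λ1) $\ (A_h,L)\ (R,B_{h,\theta})\ (U_{\tau,\theta},R)\ [\mu]\ (L,R)\ (L,T_0)$;

(V2) $\ (T_0,R)\ [\mu-1]\ (L,R)\ (L,R)\ (L,R)\ (L,T_0)\ [1]$.

Put $\mu=q-5$ and replace each $[k]$ by $k$ corners $(L,R)$. In all three cases, we get a legal vertex of degree $q$. In (V2), the corner inserted at $[1]$ is the first corner of (V).

In a coloured word, we now allow the corner $(L,R)$ of a block with $Y$ empty to be a **loop**: its two sides then have the same colour. All other corners are **plain**, and are given by arcs with the right labels and any weight. Form $W$ as in section 3.1, with weight zero outside the blocks, and listing each coloured block five times. The numbers of loops and of plain corners are then both multiples of $5$, and so is $n$. Choose $r$ so that $(*)$ holds. The word $W$ does not depend on $q$.

*The angles*

For a given $q$, put $\mu=q-5$, $Q=q^3$, $\delta_g=\varepsilon Q^g$ for $0\le g\le4$, and $\zeta=\varepsilon Q^5$. A loop on a colour of grade $g$ gets the angle
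$$2\pi/q+\delta_g-5\zeta.$$
A plain corner of weight $\sum\omega_g\mathbf e_g$ gets the angle
$$2\pi/q-\textstyle\sum_g\omega_g\delta_g+(q-5)\zeta.$$
Here $\varepsilon>0$ is a rational multiple of $\pi$. We take it so small that all angles are within $\pi/(2q^2)$ of $2\pi/q$ and that the polygon of Lemma 7 exists. Such an $\varepsilon$, and such a polygon $P_q$, are found by search, using Tarski's theorem. It remains to prove that $P_q$ tiles if and only if $\Pi$ has a run for this $q$.

Consider a tiling by $P_q$. At most $2q$ corners meet at a point, so their deviations from $2\pi/q$ add up to less than $\pi/q$. As in section 3.3, the tiling is therefore edge-to-edge, with $q$ corners at each vertex.

Suppose that a vertex has $a$ plain corners, of total weight $\sum n_g\mathbf e_g$, and $\lambda_g$ loops of grade $g$. Its angles add up to $2\pi$ if and only if
$$\sum_{g=0}^4(\lambda_g-n_g)\,Q^g+q(a-5)\,Q^5=0.$$
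All the coefficients are integers of absolute value less than $Q$. So this equation means that $a=5$ and $\lambda_g=n_g$ for all $g$.

The colour does not change across a loop, so the five plain corners give a closed walk of length $5$. By Lemma 5(i), their tiles have the same handedness, and their kinds form an admitted sequence. The five colours have distinct grades. Hence the loops are exactly at the places, and in the numbers, prescribed by (V1), (Λ1) or (V2).

We must also check the handedness of the tiles which have a loop at this vertex. In the three patterns, a loop is never adjacent to a corner $(A_h,L)$ or $(R,B_{h,\theta})$. If a tile has a loop at one end of an edge, it has one of these two corners at the other end, where the tile across the edge must therefore have a plain corner. So every edge has an end at which both tiles have plain corners. It follows that all tiles have the same handedness. After a possible reflection the labelling is legal, and Lemma 4 gives a run.

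Conversely, given a run, repeat the construction of Lemma 6. Only the choice of the cycles changes.

- To extend a plain corner of weight $\omega$, use (V1). Give two of the other corners the weights $-\omega$ and $\mu\mathbf e_g$, for the appropriate $g$.
- To extend a loop on a colour of grade $g$, use a cycle (V2) with this colour at the place $[1]$. Give three corners the weights $\mathbf e_g$, $-\mathbf e_{g+1}$ and $\mu\mathbf e_{g+1}$.
- To reserve a cycle, use (Λ1), with one corner of weight $\mu\mathbf e_g$, for the appropriate $g$.

The remaining weights are zero. In each case, insert the prescribed loops. The displayed equation then holds, so the angles add up to $2\pi$. Each new tile again receives a coloured block, which occurs in $W$. König's lemma gives a placement of $W$ on all tiles of $\{n,q\}$, with matching colours and with angle sum $2\pi$ at every vertex. Gluing copies of $P_q$ accordingly gives a tiling of the hyperbolic plane. This proves Theorem 2. $\square$

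The **Heesch number** of a tile is the greatest number of successive coronas of copies of it which can surround it. By compactness, it is infinite exactly when the tile tiles.

**Corollary 1** *For the fixed integer $n$ of Theorem 2, the finite Heesch numbers of convex $n$-gons are unbounded.*

*Proof.* An area estimate bounds the number of tiles in $j$ coronas, so their existence is decidable by Tarski's theorem. If the finite Heesch numbers were at most $H$, testing for $H+1$ coronas would decide whether $P_q$ tiles. $\square$

In [13], the number of sides grows with the Heesch number. We also get a version for one tile of Corollary 2 of [14]. Call a tiling recursive if the position of $W$ on the tiles of $\{n,q\}$ is a recursive function.

**Corollary 2** *There is a convex polygon with all angles $2\pi/3$ which tiles the hyperbolic plane, but has no recursive tiling.*

*Proof.* Jeandel [11] constructed a Turing machine which runs forever from some configuration, but halts from every recursive one. Write it as a stack program, with one stack for each half of the tape, and apply Lemmas 6 and 7 to it with $q=3$. The resulting polygon tiles. A recursive tiling would give a recursive run. The unmatched pops of this run, completed by blanks if a stack has only finitely many, would give a recursive configuration from which the machine does not halt. $\square$

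## Conclusion

The number of tiles cannot be lowered further, and convexity does not make the problem decidable. The two theorems cannot be merged. If both the number of sides and the common angle $2\pi/q$ are fixed, then tiling depends only on which sides are equal, and there are finitely many cases.

The integer $n$ of Theorem 2 is very large, and we do not know its least possible value. In particular, we prove nothing about triangles.

Finally, the construction depends on the growth of the rows: each tile uses at most four sides to meet its own row and the previous one, and leaves all the others to its children. This is impossible in the Euclidean plane, where the problem for a single tile remains open.
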